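\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Witt}{\mathbf{W}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
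\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\pf}{1/p^{\infty}}
\newcommand{\et}{\text{\'{e}t}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Arc}{Arc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\id}{id}

\title[Arbitrary Frobenius Modules]{A Riemann-Hilbert Correspondence for Arbitrary Frobenius Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
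\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\setcounter{theorem}{0}

Fix a prime number $p$. A {\it perfect Frobenius module} over a commutative $\F_p$-algebra $R$ is an $R$-module $M$ with an additive bijection $\varphi: M \to M$ satisfying $\varphi(rx) = r^p \varphi(x)$. These form an abelian category $\Mod_R^{\perf}$. Extending work of Katz \cite{Katz} and of B\"{o}ckle and Pink \cite{BP}, Bhatt and Lurie gave a sheaf-theoretic description of part of this category (\cite[Theorem 1.0.2]{BL}):

\begin{theorem}[Bhatt-Lurie]\label{thm.BL}
For every commutative $\F_p$-algebra $R$, the category of \'{e}tale sheaves of $\F_p$-vector spaces on $\Spec(R)$ is equivalent to the category of {\em algebraic} objects of $\Mod_R^{\perf}$: those in which each element is annihilated by a monic polynomial in $\varphi$.
\end{theorem}

Algebraicity is a strong restriction. It fails for the free object on one generator, and for the perfection of $\F_p[t^{\pm 1}]$ as a module over $\F_p[t]$. The purpose of this paper is to remove it. To make room for the new objects, we consider sheaves defined on all perfect $R$-algebras, using the arc-topology of \cite{BM}. We call a functor
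$$ \sG: \{ \text{perfect $R$-algebras} \} \to D^b(\F_p)$$
a {\it constructible arc-sheaf} if it satisfies arc-descent and commutes with filtered colimits and with arbitrary products. Our main result is the following:

\begin{theorem}\label{thm.main}
For every commutative $\F_p$-algebra $R$, there is an equivalence of $\infty$-categories
$$ \xymatrix{ \{ \text{constructible arc-sheaves over $R$} \} \ar[d]^{\RH} \\
\{ \text{compact objects of $D(\Mod_R^{\perf})$} \}. }$$
It extends to an equivalence from the $\infty$-category of functors which are filtered colimits of constructible arc-sheaves to the entire derived category $D(\Mod_R^{\perf})$. The inverse equivalence carries $M$ to the functor
$$ \Sol(M): B \mapsto \fib\big( 1 - \varphi: B \otimes^L_{R^{\pf}} M \to B \otimes^L_{R^{\pf}} M \big).$$
\end{theorem}

In concrete terms, every constructible arc-sheaf is a retract of a finite complex $\Ga^{n_0} \to \Ga^{n_1} \to \cdots \to \Ga^{n_r}$ whose differentials are matrices with entries in $R^{\pf}[F^{\pm 1}]$. The definition of constructibility mentions neither representability nor an action of $R$; both come out of the theorem. On algebraic modules, the equivalence agrees with that of Theorem \ref{thm.BL} (Example \ref{ex.etale}).

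We deduce Theorem \ref{thm.main} from a criterion which applies to nonconstructible sheaves as well. A bounded below arc-sheaf which commutes with filtered colimits comes from a complex of Frobenius modules if and only if each of its cohomology classes over a valuation ring generates a group of bounded transcendence degree (Theorem \ref{thm.recognition}). We also describe the abelian category $\Mod_R^{\perf}$ itself (Corollary \ref{cor.abelian}), obtain a duality on constructible arc-sheaves (Corollary \ref{cor.duality}), and treat $p^n$-torsion coefficients (Theorem \ref{thm.witt}).

\subsection{Outline}

The definitions are given in \S \ref{sec.overview}. The functor $\Sol$ is fully faithful and has a right adjoint $\RH$, so the problem is to show that the counit $\Sol(\RH(\sG)) \to \sG$ is invertible. In \S \ref{sec.RH}, we reduce to the case where $R$ is a large valuation ring of rank $\leq 1$. If the counit is not invertible, the lowest cohomology of its cofiber is a nonzero sheaf $\sQ$ which has no global sections and receives no homomorphisms from $\Ga$. We reach a contradiction by constructing such a homomorphism.

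When $R$ is a field, the homomorphism is supplied by Hrushovski's group configuration theorem (\S \ref{sec.reps} and \S \ref{sec.field}). The main difficulty is the case of rank one, treated in \S \ref{sec.rankone}. There $\sQ$ vanishes on both fibers, so it is invisible on fields. We use compactness to find a smallest disc on which a section of $\sQ$ is nonconstant. On that disc, the section depends only on the residue of the coordinate, which brings us back to a problem over the residue field. The disc is defined only over an extension of $R$, and we descend using the bound on transcendence degree. The proof is assembled in \S \ref{sec.proof}, and \S \ref{sec.witt} treats Witt vector coefficients.

\subsection{The Work of Breen and Mathew}

The full faithfulness of $\Sol$ is not new. Breen proved that $\Ga$ has no higher $\F_p$-linear self-extensions on the perfect site \cite{Breen}. Mathew used this to embed $D(\Mod_R^{\perf})$ into sheaves on that site, and then showed that algebraic modules correspond to sheaves pulled back from the small \'{e}tale site \cite{Mathew}. This gives a second proof of Theorem \ref{thm.BL}, valid for unbounded complexes and $p$-power torsion coefficients. Our formula for $\RH$ is the one in \cite{Mathew}. The contribution of the present paper is an intrinsic description of the sheaves which correspond to the remaining modules.

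\subsection{Other Related Works}

Emerton and Kisin \cite{EK} treat a different class of Frobenius modules, the finitely generated unit modules, by a contravariant correspondence with constructible \'{e}tale sheaves. Over a perfect field, Mondal, Moulinos and Yang \cite{MMY} study perfect unipotent spectra and their duality; there, representability is part of the hypotheses. In rigid geometry, Mann \cite{Mann} embeds overconvergent \'{e}tale sheaves into almost Frobenius modules and identifies the perfect objects on the two sides. The sheaves in \S \ref{sec.rankone} are close relatives of Scholze's finitary arc-sheaves on Banach rings \cite{Scholze}.

Our reduction to valuation rings follows the methods of \cite{BM}. The arguments of \S \ref{sec.reps} are adapted from geometric stability theory (see \cite{Pillay, Lascar, Ziegler}, and \cite{Rovinsky} for representations of automorphism groups of fields). The idea of controlling a group over a spherically complete field by algebraic groups over the residue field comes from the theory of stable domination \cite{HHM, HRK}. We do not use the results of that theory, since our groups need not be definable.

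\section{Overview}\label{sec.overview}
\setcounter{theorem}{0}

This section introduces the two sides of the correspondence and states the criterion from which Theorem \ref{thm.main} will follow. Neither side changes when $R$ is replaced by its perfection (\cite[Proposition 3.4.3]{BL}), so {\it we assume from now on that $R$ is perfect}. Derived categories are regarded as $\infty$-categories, with cohomological indexing.

\subsection{Arc-Sheaves}

\begin{notation}
Let $\CAlg_R^{\perf}$ be the category of perfect $R$-algebras. An object is {\it finitely presented} if it is the perfection of a finitely presented $R$-algebra; an example is $P_n = R[x_1, \ldots, x_n]^{\pf}$. We evaluate functors on imperfect $R$-algebras by first passing to the perfection.

A functor on $\CAlg_R^{\perf}$ is {\it finitary} if it commutes with filtered colimits. Let $\calP(R)$ be the $\infty$-category of finitary functors $\CAlg_R^{\perf} \to D(\F_p)$, or equivalently of all functors on finitely presented objects. For $\sG \in \calP(R)$, we write $H^i \sG$ for the functor $B \mapsto H^i(\sG(B))$, and say that $\sG$ is {\it bounded below} if $H^i \sG = 0$ for $i \ll 0$. We let $\Ga \in \calP(R)$ be the functor $B \mapsto B$.
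\end{notation}

\begin{definition}
A map $B \to B'$ is an {\it arc-cover} if every map from $B$ to a valuation ring of rank $\leq 1$ extends to $B'$ after a faithfully flat extension of the valuation ring. A functor $\sG$ is an {\it arc-sheaf} if it preserves finite products and, for every arc-cover, $\sG(B)$ is the totalization of $\sG(B') \rightrightarrows \sG(B' \otimes_B B') \cdots$. Let $\Arc^+(R) \subseteq \calP(R)$ be the full subcategory of bounded below arc-sheaves. A finitary arc-sheaf is {\it constructible} if it takes values in bounded complexes and commutes with all products.
\end{definition}

We will use the following facts:
\begin{itemize}
\item[(A1)] Faithfully flat maps are arc-covers. So is $W \to W_{\frp} \times W/\frp$, for a prime $\frp$ in a valuation ring $W$ (\cite[Corollary 2.9]{BM}).
\item[(A2)] The functor $\Ga$ is an arc-sheaf (\cite[\S 5]{BM}). It is therefore constructible.
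\item[(A3)] If $B \to B'$ carries an ideal $I$ bijectively to an ideal $I'$, then $\sG(B) \simeq \sG(B') \times_{\sG(B'/I')} \sG(B/I)$ for all $\sG \in \Arc^+(R)$ (\cite[Theorem 4.1]{BM}).
\end{itemize}

\begin{remark}\label{rem.closure}
The subcategory $\Arc^+(R)$ is closed under fibers, cofibers, retracts, and uniformly bounded below filtered colimits. If $\sG \in \Arc^+(R)$ is nonzero, its lowest nonzero cohomology functor $\sQ$ is an {\it abelian sheaf}. By this we mean a finitary functor to $\F_p$-vector spaces which preserves finite products and for which $\sQ(B)$ is the equalizer of $\sQ(B') \rightrightarrows \sQ(B' \otimes_B B')$ for every arc-cover.
\end{remark}

\begin{lemma}\label{lem.universal}
Let $\sG$ be a constructible arc-sheaf. Then $H^i \sG = 0$ for $|i| \gg 0$. For each $i$, there is a finitely presented algebra $A$ and a class $u \in H^i \sG(A)$ such that every class in every $H^i \sG(B)$ is the image of $u$ under some map $A \to B$.
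\end{lemma}

\begin{proof}
If $H^i \sG(B_i) \neq 0$ for infinitely many $i$, then $\sG(\prod B_i)$ is unbounded. For the second assertion, let $(B_{\alpha}, h_{\alpha})$ run over the isomorphism classes of pairs with $B_{\alpha}$ finitely presented and $h_{\alpha} \in H^i \sG(B_{\alpha})$. Choose $(A,u)$ mapping to the class $(h_{\alpha}) \in H^i \sG(\prod B_{\alpha})$.
\end{proof}

\subsection{The Solution Functor}

\begin{construction}
Let $\Lambda = R[F^{\pm 1}]$, where $Fr = r^p F$. Then $\Mod_R^{\perf}$ is the category of left $\Lambda$-modules. Every $B \in \CAlg_R^{\perf}$ is a right $\Lambda$-module via $b \cdot F = b^{1/p}$. We define $\Sol: D(\Lambda) \to \calP(R)$ by
$$ \Sol(M)(B) = (B \otimes^L_{\Lambda} M)[-1].$$
Left multiplication by $1-F$ on $B[F^{\pm 1}]$ is injective with cokernel $B$, so this agrees with the formula in Theorem \ref{thm.main}.
\end{construction}

The functor $\Sol$ preserves colimits and carries $\Lambda$ to $\Ga[-1]$. It therefore carries compact objects to constructible arc-sheaves.

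\begin{example}\label{ex.etale}
Let $M$ be the algebraic module associated to an \'{e}tale sheaf $\sF$. Then $B \otimes^L_R M$ is discrete and is associated to the pullback of $\sF$ (\cite[Theorem 3.5.1, Proposition 6.2.2]{BL}). By \cite[Propositions 7.1.1 and 7.2.1]{BL}, we have $\Sol(M)(B) = R\Gamma_{\et}(\Spec(B), \sF)$.
\end{example}

\begin{example}
For $f \in R$, the compact module $R[f^{-1}] = \Lambda/\Lambda(f^{p-1}F - 1)$ corresponds to $B \mapsto R\Gamma_{\et}(\Spec(B[f^{-1}]), \F_p)$.
\end{example}

\begin{remark}\label{rem.free}
The Frobenius permutes the nonconstant monomials of a perfected polynomial algebra freely. Such an algebra is therefore the direct sum of $R$ and a free right $\Lambda$-module. In particular,
$$ \Sol(M)(P_1) \simeq \Sol(M)(R) \oplus \bigoplus_{n > 0, \, p \nmid n} M[-1].$$
\end{remark}

\begin{warning}
Theorem \ref{thm.main} is false for the flat topology. Over $R = \F_p[t]^{\pf}$, the functor $B \mapsto \{ b \in B: tb = 0\}$ satisfies flat descent and commutes with products and filtered colimits. It is nonzero but vanishes on $P_1$, so it is not of the form $\Sol(M)$. Boundedness cannot be omitted either, as $\bigoplus_{n \geq 0} \Ga[-n]$ shows.
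\end{warning}

\begin{lemma}\label{lem.solsheaf}
If $R$ has finite weak global dimension (for example, if $R$ is a valuation ring), then $\Sol$ carries $D^+(\Lambda)$ into $\Arc^+(R)$.
\end{lemma}

\begin{proof}
It is enough to show that $B \mapsto B \otimes^L_R M$ belongs to $\Arc^+(R)$ for $M \in D^+(R)$. For flat modules, this follows from (A2) and Lazard's theorem. Finite flat resolutions give the result for bounded complexes. The general case follows by writing $M = \varinjlim \tau^{\leq n} M$.
\end{proof}

\subsection{The Recognition Theorem}

We say that a valuation ring (possibly a field) is {\it aic} if its fraction field is algebraically closed.

\begin{definition}
Let $H$ be a finitary functor from $\CAlg_R^{\perf}$ to $\F_p$-vector spaces, let $W$ be an aic valuation ring over $R$, and let $h \in H(W)$.
\begin{itemize}
\item We write $\ed(h) \leq N$ if $h$ comes from $H(W \cap K)$ for some algebraically closed subfield $K \subseteq \Frac(W)$ which contains the image of $R$ and has transcendence degree $\leq N$ over it.
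\item We say that $h$ is {\it finite-dimensional} if there is an integer $N$ such that $\ed(\sigma_1(h) + \cdots + \sigma_m(h)) \leq N$ for every finite list of $R$-algebra maps $\sigma_i: W \to W'$ to an aic valuation ring.
\end{itemize}
We say that $H$ is {\it locally finite-dimensional} if every such $h$ is finite-dimensional.
\end{definition}

\begin{theorem}\label{thm.recognition}
An object $\sG \in \Arc^+(R)$ belongs to the essential image of $\Sol$ if and only if each $H^i \sG$ is locally finite-dimensional.
\end{theorem}

For example, the condition holds with $N = 0$ whenever $\sG$ is invariant under faithfully flat extensions of aic valuation rings. This includes all \'{e}tale sheaves. The necessity of the condition is part $(2)$ of the next lemma.

\begin{lemma}\label{lem.lfd}
\begin{itemize}
\item[$(1)$] Finite-dimensional classes are preserved by natural transformations, by maps of aic valuation rings, and by restriction to a larger base ring.
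\item[$(2)$] If $\sG$ is constructible or has the form $\Sol(M)$, then each $H^i \sG$ is locally finite-dimensional.
\item[$(3)$] A finitary subfunctor $H'$ of a locally finite-dimensional functor $H$ is locally finite-dimensional.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion $(1)$ is clear. For constructible $\sG$, Lemma \ref{lem.universal} bounds $\ed$ on $H^i \sG$ by the number of generators of $A$. This proves $(2)$, because $\Sol(M)$ is a filtered colimit of constructible arc-sheaves.

For $(3)$, it is enough to see that $(H/H')(W_0) \to (H/H')(W)$ is injective when $W_0 = W \cap K$ with $K$ algebraically closed. This holds because every finitely generated $W_0$-subalgebra of $W$ retracts onto $W_0$. If $W_0$ is a field, this is the Nullstellensatz. Otherwise, it is Robinson's theorem that a nontrivially valued algebraically closed field is existentially closed in its valued extensions.
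\end{proof}

\section{The Riemann-Hilbert Functor}\label{sec.RH}
\setcounter{theorem}{0}

In \S \ref{sub.ff}, we construct the functor $\RH$ and recall why $\Sol$ is fully faithful. In \S \ref{sub.val} and \S \ref{sub.fibers}, we localize the obstruction to essential surjectivity, first to valuation rings and then away from their two fibers. In \S \ref{sub.generic}, we show that a homomorphism out of $\Ga$ can be built from its value at a generic point.

\subsection{Full Faithfulness of the Solution Functor}\label{sub.ff}

\begin{construction}
The functor $\Sol$ has a right adjoint $\RH: \calP(R) \to D(\Lambda)$, given by $\RH(\sG) = \RHom(\Ga, \sG)[1]$. We let $\Err(\sG)$ denote the cofiber of the counit $\Sol(\RH(\sG)) \to \sG$.
\end{construction}

\begin{remark}\label{rem.tower}
The identity functor on $\F_p$-vector spaces has a resolution whose terms are finite sums of the functors $U \mapsto \F_p[U^n]$ (\cite[\S 10]{FLS}). Apply this to $\Ga$, and note that $\F_p[\Ga^n]$ corepresents evaluation at $P_n$. We find that $\RHom(\Ga, \sG)$ is the limit of a tower whose $i$th layer ($i \geq 0$) is a finite sum of complexes $\sG(P_n)[-i]$. The tower is functorial in $\sG$ and in endomorphisms of $\Ga$. It has two consequences:
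\begin{itemize}
\item[$(a)$] If $H^i \sG = 0$ for $i < c$, then $\RHom(\Ga, \sG)$ lies in degrees $\geq c$, and its cohomology in degree $c$ is $\Hom(\Ga, H^c \sG)$.
\item[$(b)$] The functor $\RH$ commutes with filtered colimits of objects which are uniformly bounded below on the algebras $P_n$.
\end{itemize}
\end{remark}

\begin{proposition}[Breen, Mathew]\label{prop.ff}
The functor $\Sol$ is fully faithful.
\end{proposition}

\begin{proof}
Breen's theorem \cite{Breen} states that, for $R = \F_p$, the complex $\RHom(\Ga, \Ga)$ is concentrated in degree zero, with basis the maps $x \mapsto x^{p^n}$ for $n \in \Z$. If $U$ is an $R$-module, then $\Sol(\Lambda \otimes_R U)[1]$ carries $P_n$ to $\F_p[x_1, \ldots, x_n]^{\pf} \otimes_{\F_p} U$. By Remark \ref{rem.tower}, the unit $M \to \RH(\Sol(M))$ is therefore invertible for $M = \Lambda \otimes_R U$. Every discrete $\Lambda$-module $M$ has a resolution
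$$ 0 \to \Lambda \otimes_R M \to \Lambda \otimes_R M \to M \to 0,$$
whose first map is $\lambda \otimes x \mapsto \lambda \otimes x - \lambda F^{-1} \otimes Fx$. So the unit is invertible for bounded complexes, and for bounded below complexes by $(b)$. Finally, $P_n$ is flat over $R$, so $\Sol(M)(P_n) = \varprojlim_m \Sol(\tau^{\geq -m} M)(P_n)$. The general case follows by passing to the limit.
\end{proof}

We say that $\sG$ is {\it linear} if it belongs to the essential image of $\Sol$. By Proposition \ref{prop.ff}, this is equivalent to $\Err(\sG) = 0$. Moreover, $\RH(\Err(\sG)) = 0$ for every $\sG$.

\subsection{Reduction to Valuation Rings}\label{sub.val}

\begin{definition}
A {\it test ring} is a valuation ring with uncountable residue field which is either an algebraically closed field, or the ring of integers of an algebraically closed, spherically complete field with value group $\mathbf{R}_{>0}$.
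\end{definition}

Every valuation ring of rank $\leq 1$ has a faithfully flat extension which is a test ring.

\begin{proposition}\label{prop.valuative}
Let $\sG \in \Arc^+(R)$. If the restriction $\sG|_V \in \Arc^+(V)$ is linear for every test ring $V$ over $R$, then $\sG$ is linear.
\end{proposition}

The proof uses a detection principle from \cite{BM}, whose argument we recall.

\begin{lemma}\label{lem.detect}
Let $\sQ$ be an abelian sheaf and let $s \in \sQ(B)$ be nonzero. Then $s$ has nonzero image under some map from $B$ to a test ring.
\end{lemma}

\begin{proof}
Choose an arc-cover $B \to \prod_{i \in I} W_i$ by a product of perfect valuation rings. The subsets $J \subseteq I$ for which $s$ vanishes on $\prod_{i \in J} W_i$ form a proper ideal of subsets of $I$. Choose an ultrafilter disjoint from this ideal. Since $\sQ$ is finitary, $s$ is nonzero on the ultraproduct $W$, which is a valuation ring.

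By finitariness and Zorn's lemma, there is a minimal interval $\frp \subseteq \frakq$ of primes of $W$ such that $s$ is nonzero on $(W/\frp)_{\frakq}$. By (A1), this ring has rank $\leq 1$. The class remains nonzero on a faithfully flat extension which is a test ring.
\end{proof}

\begin{notation}\label{not.push}
For $B \in \CAlg_R^{\perf}$, define $\sG_B \in \calP(R)$ by $\sG_B(A) = \sG(B \otimes_R A)$. Perfect $R$-algebras are Tor-independent (\cite{BS}; see \cite[Remark 3.5.5]{BL}). So if $\sG|_B = \Sol(M)$, then $\sG_B = \Sol(M)$, where $M$ is now regarded as a $\Lambda$-module.
\end{notation}

\begin{proof}[Proof of Proposition \ref{prop.valuative}]
Fix a finitely presented algebra $A$. It has finite Tor-dimension over $R$: it is obtained from some $P_n$ by finitely many quotients by ideals of the form $(f^{\pf})$, and these ideals are flat (\cite[Lemma 3.5.4]{BL}). By Remark \ref{rem.tower}, the exact functor $\sG \mapsto \Err(\sG)(A)$ therefore changes lower cohomological bounds by at most a constant, and commutes with uniformly bounded below filtered colimits. The first property implies that it also commutes with uniformly bounded below totalizations, since these are computed by finite limits in any given degree.

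It follows that $B \mapsto \Err(\sG_B)(A)$ belongs to $\Arc^+(R)$. It vanishes on test rings by Notation \ref{not.push}. Applying Lemma \ref{lem.detect} to its lowest cohomology, we see that it vanishes identically. Taking $B = R$ gives $\Err(\sG)(A) = 0$.
\end{proof}

\subsection{Sheaves with Vanishing Fibers}\label{sub.fibers}

Let $V$ be a test ring of rank one, with fraction field $C$, maximal ideal $\frakm$, and residue field $k$. We say that a functor on $\CAlg_V^{\perf}$ {\it has vanishing fibers} if it vanishes on all $C$-algebras and all $k$-algebras.

\begin{proposition}\label{prop.fibers}
Let $\sG \in \Arc^+(V)$. If $\sG|_C$ and $\sG|_k$ are linear, then $\Err(\sG)$ has vanishing fibers.
\end{proposition}

\begin{proof}
The objects $\sG_C$ and $\sG_k$ are linear. Replacing $\sG$ by $\fib(\sG \to \sG_C \oplus \sG_k)$ does not change $\Err(\sG)$, so we may assume that $\sG$ has vanishing fibers. Set $M = \RHom(\Ga, \sG)$. It is enough to show that $C \otimes_V M = 0$ and that $\frakm \otimes_V M \to M$ is invertible, for then $\Sol(M)$ has vanishing fibers.

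An element $c \in V$ acts on the tower of Remark \ref{rem.tower} through the substitutions $x_i \mapsto c x_i$. Sequential colimits along these maps can be computed layer by layer, since the $i$th layer lies in degrees tending to infinity with $i$. Choose a nonzero $t \in \frakm$.

The complex $C \otimes_V M$ is the colimit of $M$ along multiplication by $t$. The corresponding colimit of copies of $P_n$ is $V \oplus I$, where $I$ is the augmentation ideal of $C \otimes_V P_n$. Applying (A3) to the inclusion $V \oplus I \subseteq C \otimes_V P_n$, we see that the augmentation induces $\sG(V \oplus I) \simeq \sG(V)$. The colimit tower is thus the tower associated to the zero functor in place of $\Ga$. Hence $C \otimes_V M = \RHom(0, \sG) = 0$.

Next, write $\frakm = \bigcup_m t^{1/p^m} V$. The map $\frakm \otimes_V M \to M$ is given on layers by the inclusions
$$ \bigcup_m V[t^{1/p^m} x_1, \ldots, t^{1/p^m} x_n]^{\pf} = V + \frakm P_n \subseteq P_n.$$
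Applying (A3) to the ideal $\frakm P_n$, we see that $\sG$ inverts these inclusions.
\end{proof}

\subsection{Generic Homomorphisms}\label{sub.generic}

For a ring $B$, let $B(x_1, \ldots, x_n)$ be the localization of $B[x_1, \ldots, x_n]$ at the polynomials whose coefficients generate the unit ideal. It is faithfully flat over $B$. For a valuation ring $B$, it is the ring of the Gauss valuation.

\begin{lemma}\label{lem.generic}
Let $V$ be a test ring and let $\sQ$ be an abelian sheaf over $V$. Suppose that $\phi \in \sQ(V(x))$ is nonzero and that $\phi(x+y) = \phi(x) + \phi(y)$ in $\sQ(V(x,y))$. Then $\Hom(\Ga, \sQ) \neq 0$.
\end{lemma}

\begin{proof}
Call an $n$-tuple in a $V$-algebra $B$ {\it generic} if it defines a map $V(x_1, \ldots, x_n) \to B$. If $z$ and $b+z$ are generic elements of $B$, set $\psi_z(b) = \phi(b+z) - \phi(z)$. In $B(w)$, the pairs $(z, w-z)$ and $(b+z, w-z)$ are generic. Hence
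$$ \phi(w) = \phi(z) + \phi(w-z), \qquad \phi(b+w) = \phi(b+z) + \phi(w-z),$$
so $\psi_z(b)$ has image $\psi_w(b)$ in $\sQ(B(w))$. It follows that $\psi_z(b)$ does not depend on $z$.

For any $b \in B$, the element $\psi_w(b) \in \sQ(B(w))$ therefore descends to an element $\psi(b) \in \sQ(B)$, naturally in $B$. The identity $\psi_w(b+b') = \psi_{b'+w}(b) + \psi_w(b')$ shows that $\psi$ is additive. It is nonzero because $\psi(x) = \phi$.
\end{proof}

\section{Representations of Automorphism Groups}\label{sec.reps}
\setcounter{theorem}{0}

Let $\Omega$ be an uncountable algebraically closed field of characteristic $p$. This section shows how a bound on transcendence degree forces a representation of $\Aut(\Omega/k)$ to receive a map from the additive group (Proposition \ref{prop.additive}).

All subfields in this section are assumed to have smaller cardinality than $\Omega$. A bar denotes algebraic closure, and {\it independent} means algebraically disjoint. For an algebraically closed subfield $K_0$ and subfields $K_1, K_2 \supseteq K_0$, we use two standard facts:
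\begin{itemize}
\item[(I1)] Some conjugate of $K_1$ under $\Aut(\Omega/K_0)$ is independent from $K_2$ over $K_0$.
\item[(I2)] If $\sigma \in \Aut(\Omega/K_0)$ and both $K_1$ and $\sigma K_1$ are independent from $K_2$ over $K_0$, then $\sigma|_{K_1}$ extends to an element of $\Aut(\Omega/K_2)$.
\end{itemize}

\subsection{Fields of Definition}

Let $k \subseteq \Omega$ be algebraically closed, and let $q$ be an element of a set on which $\Aut(\Omega/k)$ acts. A {\it field of definition} for $q$ is an algebraically closed subfield $K \supseteq k$ such that $\Aut(\Omega/K)$ fixes $q$.

\begin{lemma}\label{lem.least}
If $q$ has a field of definition of finite transcendence degree over $k$, then it has a least field of definition $K_q$.
\end{lemma}

\begin{proof}
Let $K$ be a field of definition of minimal transcendence degree. It is enough to show that the stabilizer of $q$ preserves $K$. Indeed, for any field of definition $K'$, the group $\Aut(\Omega/K')$ will then preserve $K$, which forces $K \subseteq K'$.

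Among the conjugates of $K$ under the stabilizer, choose $K_1$ so that $m = \trdeg(KK_1/K)$ is maximal. Note that also $m = \trdeg(KK_1/K_1)$. Let $K_2$ be a conjugate of $K$ under $\Aut(\Omega/K_1)$ such that $K_1K_2$ is independent from $KK_1$ over $K_1$. If $b$ is a transcendence basis of $K_2$ over $k$, then
$$ m = \trdeg(b/K_1) = \trdeg(b/KK_1) \leq \trdeg(b/K) \leq m.$$
So the locus of $b$ over $\overline{KK_1}$ is defined over both $K$ and $K_1$. It is then defined over $K_0 = K \cap K_1$, since a subvariety of affine space has a least field of definition. Thus $K_2$ is independent from $K_1$ over $K_0$.

Let $\sigma \in \Aut(\Omega/K_0)$. After conjugating $K_2$ over $K_1$, we may assume that it is independent from $K_1 \cdot \sigma K_1$ over $K_0$. By (I2), $\sigma$ agrees on $K_1$ with an element of $\Aut(\Omega/K_2)$. Since $K_1$ and $K_2$ are fields of definition, $\sigma q = q$. So $K_0$ is a field of definition, and minimality gives $K_0 = K$. Hence $m = 0$.
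\end{proof}

\begin{definition}
Let $S$ be an $\F_p$-linear representation of $\Aut(\Omega/k)$. We let $\ed(S)$ be the least $d \leq \infty$ such that every element of $S$ has a field of definition of transcendence degree $\leq d$ over $k$.
\end{definition}

The next lemma is an analogue of the fact that a subgroup of full dimension in an algebraic group contains the identity component.

\begin{lemma}\label{lem.component}
Let $k_1 \subseteq k_2$ be algebraically closed, let $S_i$ be a representation of $\Aut(\Omega/k_i)$, and let $S_1 \subseteq S_2$ be an $\Aut(\Omega/k_2)$-equivariant inclusion. Suppose that $\ed(S_2) \leq \ed(S_1) = d < \infty$. Then $\sigma r - r \in S_1$ for all $r \in S_2$ and $\sigma \in \Aut(\Omega/k_2)$.
\end{lemma}

\begin{proof}
Let $K$ be the least field of definition of $r$ over $k_2$, and set $E = \overline{K \cdot \sigma K}$. Choose $q \in S_1$ whose least field of definition $K_q$ over $k_1$ has transcendence degree $d$ and is independent from $E$ over $k_1$. Let $K'$ be the least field of definition of $q + r$ over $k_2$. Then $K_q \subseteq \overline{K'E}$, so
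$$\trdeg(K'E/E) \geq d \geq \trdeg(K'/k_2).$$
Thus $K'$ is independent from $E$ over $k_2$. By (I2), there is $\tau \in \Aut(\Omega/K')$ with $\tau r = \sigma r$. Since $\tau$ fixes $q+r$, we get $\sigma r - r = q - \tau q \in S_1$.
\end{proof}

\subsection{Construction of Additive Maps}

\begin{proposition}\label{prop.additive}
Let $k \subseteq \Omega$ be uncountable and algebraically closed. Let $S \neq 0$ be a representation of $\Aut(\Omega/k)$ with $\ed(S) < \infty$ and no nonzero invariants. Then there is a nonzero equivariant additive map $\Omega \to S$.
\end{proposition}

We use the group configuration theorem, combined with the fact that groups definable in algebraically closed fields are algebraic. For the following form, see \cite[Chapter 5, Theorem 4.5]{Pillay}, and also \cite{EH} and \cite[\S 3]{BB}.

\begin{theorem}[Hrushovski]\label{thm.config}
Let $k$ be as above, and let $K_1$, $K_2$, $K_3$, $K_{12}$, $K_{13}$, $K_{123}$ be algebraically closed subfields of $\Omega$ of finite transcendence degree over $k$. Call the index triples
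$$\{1,2,12\}, \quad \{1,3,13\}, \quad \{2,13,123\}, \quad \{3,12,123\}$$
{\em lines}. Suppose that each field on a line is algebraic over the compositum of the other two, and that any three fields which do not form a line are independent over $k$. Then there is a connected algebraic group $J$ over $k$, with independent generic points $a, b \in J(\Omega)$, such that $K_1 = \overline{k(a)}$, $K_2 = \overline{k(b)}$, and $K_{12} = \overline{k(ab)}$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop.additive}]
Set $d = \ed(S) > 0$. Choose $q_1, q_2, q_3 \in S$ whose least fields of definition have transcendence degree $d$ and are independent over $k$. Consider the least fields of definition of
$$ q_1, \quad q_2, \quad q_3, \quad q_1+q_2, \quad q_1+q_3, \quad q_1+q_2+q_3.$$
On a line, each element is a sum or difference of the other two. Three elements not on a line generate a group containing $q_1$, $q_2$ and $q_3$. The compositum of their fields then has transcendence degree $3d$, so these fields are independent, each of transcendence degree $d$. We can therefore choose $J$, $a$ and $b$ as in Theorem \ref{thm.config}.

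Let $\Aut(\Omega/k)$ act on the group $J(\Omega) \times S$. Let $X_1$, $X_2$, $X_3$ be the orbits of $(a,q_1)$, $(b,q_2)$, $(ab, q_1+q_2)$. We call elements independent if their least fields of definition are independent over $k$. By (I2), the independent pairs in a product of two orbits form a single orbit. So $xy \in X_3$ for independent $(x,y) \in X_1 \times X_2$, and $zy^{-1} \in X_1$ for independent $(z,y) \in X_3 \times X_2$. Counting transcendence degrees also gives:
\begin{itemize}
\item[$(\ast)$] If $x \in X_i$ is independent from a field $E \supseteq K_{\gamma}$ and $x \gamma \in X_j$, then $x \gamma$ is independent from $E$.
\end{itemize}
Let $\Gamma$ be the set of $\gamma \in J(\Omega) \times S$ such that $x \gamma \in X_1$ for some (equivalently, every) $x \in X_1$ independent from $\gamma$. By $(\ast)$, this is an invariant subgroup, and it contains $y y'^{-1}$ for all $y, y' \in X_2$. Every point of $J(\Omega)$ is a quotient of two generic points, so $\Gamma \to J(\Omega)$ is surjective.

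Suppose that $(1,s) \in \Gamma$, and choose $(a',q') \in X_1$ independent from $s$. Then $(a', q'+s) \in X_1$, so both $q'$ and $q'+s$ are defined over $\overline{k(a')}$. Thus $K_s$ is contained in $\overline{k(a')}$ and independent from it. It follows that $s$ is invariant, so $s = 0$.

So $\Gamma$ is the graph of an equivariant homomorphism $J(\Omega) \to S$. It is nonzero, because its image contains all differences of conjugates of $q_2$. It factors through the largest commutative quotient of $J$ which is killed by $p$. That quotient is isomorphic to some $\Ga^n$ (\cite[Chapter VII, Proposition 11]{Serre}), and we restrict to a suitable factor.
\end{proof}

\section{The Case of a Field}\label{sec.field}
\setcounter{theorem}{0}

In this section, we prove the vanishing result needed when the base is a field:

\begin{proposition}\label{prop.field}
Let $k$ be an uncountable algebraically closed field, and let $\sQ$ be an abelian sheaf over $k$ with $\sQ(k) = 0$ and $\Hom(\Ga, \sQ) = 0$. Then every finite-dimensional class $h \in \sQ(W)$ vanishes.
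\end{proposition}

\subsection{Classes over Fields}

\begin{lemma}\label{lem.fieldinv}
Let $\Omega \supseteq k$ be algebraically closed, and let $L \supseteq k$ be a subfield of smaller cardinality. Then $\sQ(L) = \sQ(\Omega)^{\Aut(\Omega/L)}$.
\end{lemma}

\begin{proof}
By Galois descent, we may assume that $L$ is algebraically closed. An invariant class comes from some $q \in \sQ(A)$, where $A \subseteq \Omega$ is a finitely generated $L$-algebra. Comparing with an independent conjugate of $A$, we see that the two pullbacks of $q$ agree on $\Frac(A \otimes_L A)$. They therefore agree on $(A \otimes_L A)[f^{-1}]$ for some $f \neq 0$. Choose an $L$-point $a: A \to L$ with $(\id \otimes a)(f) \neq 0$. Then $q = a(q)$ in $\sQ(\Omega)$.
\end{proof}

\begin{lemma}\label{lem.fieldcase}
Proposition \ref{prop.field} holds when $W$ is a field.
\end{lemma}

\begin{proof}
We may enlarge $W$ to an algebraically closed field $\Omega$ with $|\Omega| > |k|$. Suppose that $h \neq 0$, and let $S \subseteq \sQ(\Omega)$ be the span of its conjugates under $\Aut(\Omega/k)$. Then $\ed(S) < \infty$, and $S$ has no nonzero invariants by Lemma \ref{lem.fieldinv}. Proposition \ref{prop.additive} gives a nonzero equivariant additive map $\psi: \Omega \to S$. Let $x \in \Omega$ be transcendental over $k$. Then $\phi = \psi(x)$ is nonzero, since the conjugates of $x$ generate $\Omega$ additively. It belongs to $\sQ(k(x))$ by Lemma \ref{lem.fieldinv} and satisfies the hypothesis of Lemma \ref{lem.generic}. This contradicts $\Hom(\Ga, \sQ) = 0$.
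\end{proof}

\subsection{Classes over Valuation Rings}

A class which vanishes on fields can be placed at any one step of a long chain of specializations. Adding many such copies will violate the bound on transcendence degree.

\begin{proof}[Proof of Proposition \ref{prop.field}]
Suppose that $h \neq 0$. By Lemma \ref{lem.fieldcase}, $h$ vanishes under every map from $W$ to a field. Let $N$ be a bound as in the definition of finite-dimensionality, set $m = N+1$, and let $\kappa$ be the residue field of $W$. For $0 \leq j \leq m$, let $\frp_j$ be the kernel of
$$ W^{\otimes m} \to \kappa^{\otimes j} \otimes W^{\otimes (m-j)},$$
with tensor products over $k$. These form a chain of prime ideals. Choose an aic valuation ring $W' \supseteq W^{\otimes m}$ with a chain of primes $\frakq_0 \subset \cdots \subset \frakq_m$ lying over them. Let $\sigma_1, \ldots, \sigma_m: W \to W'$ be the resulting maps, and set $s = \sum \sigma_i(h)$.

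Put $W'_j = (W'/\frakq_{j-1})_{\frakq_j}$. The map $W \to W'_j$ induced by $\sigma_i$ is faithfully flat for $i = j$, and factors through a field for $i \neq j$. So $s$ is nonzero on each $W'_j$, and zero on each $\Frac(W'_j)$.

On the other hand, $s$ comes from a class $s_0$ on a valuation subring $W_0 \subseteq W'$ of transcendence degree $\leq N$ over $k$. This ring has rank $\leq N$, so $\frakq_{j-1} \cap W_0 = \frakq_j \cap W_0$ for some $j$. Then $W_0 \to W'_j$ factors through a field $\kappa_0$. Since $\sQ(\kappa_0) \to \sQ(\Frac(W'_j))$ is injective, $s_0$ vanishes on $\kappa_0$. Hence $s$ vanishes on $W'_j$, a contradiction.
\end{proof}

\section{The Case of Rank One}\label{sec.rankone}
\setcounter{theorem}{0}

Let $V$ be a test ring of rank one, with fraction field $C$ and residue field $k$. This section is devoted to the counterpart of Proposition \ref{prop.field}:

\begin{proposition}\label{prop.rankone}
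Let $\sQ$ be an abelian sheaf over $V$ with vanishing fibers, such that $\sQ(V) = 0$ and $\Hom(\Ga, \sQ) = 0$. Then every finite-dimensional class of $\sQ$ vanishes.
\end{proposition}

We fix such a sheaf $\sQ$. After preliminaries in \S \ref{sub.domain}, we show that a nonzero finite-dimensional class produces nonconstant classes which are fixed by inertia. We do this over an extension of $C$ in \S \ref{sub.disc}, and over $C$ itself in \S \ref{sub.descent}.

\subsection{A Universal Valued Field}\label{sub.domain}

\begin{notation}\label{not.omega}
All valued fields in this section are extensions of $C$ with real-valued absolute values, and all embeddings are isometric and $C$-linear. In particular, all value groups are $\mathbf{R}_{>0}$. For a valued field $L$, we write $L^{\circ}$ for its valuation ring and $\wt{L}$ for its residue field, and set $Q(L) = \sQ(L^{\circ})$. The functor $Q$ carries embeddings to injections.

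A valued field is {\it small} if it has cardinality $\leq 2^{|C|}$. By Krull's bound on immediate extensions, every small field has a small extension which is algebraically closed and spherically complete. Let $\Omega$ be an algebraically closed, spherically complete valued field with $|\wt{\Omega}| > 2^{|C|}$. For $L \subseteq \Omega$, let $G_L$ be the group of isometric automorphisms of $\Omega$ over $L$, and let $I_L$ be the kernel of $G_L \to \Aut(\wt{\Omega}/\wt{L})$.
\end{notation}

The following is a form of Kaplansky's embedding theorem \cite{Kaplansky}.

\begin{lemma}\label{lem.embed}
Let $L \subseteq L'$ be valued fields with $L'$ algebraically closed. Let $\alpha: L \to \Omega$ be an embedding, and let $\beta: \wt{L}' \to \wt{\Omega}$ extend its reduction. Then $\alpha$ extends to an embedding $L' \to \Omega$ with reduction $\beta$. If $L' = \Omega$ and $\beta$ is bijective, the extension is an automorphism.
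\end{lemma}

\begin{proof}
Lifts of a transcendence basis of $\wt{L}'/\wt{L}$ generate a Gauss extension of $L$, which we embed as prescribed by $\beta$. We can extend to the algebraic closure compatibly with $\beta$, since the decomposition group surjects onto the automorphism group of the residue extension. We may now assume that $L$ is algebraically closed and $L'/L$ is immediate.

For $x \in L' \setminus L$, the distances $|x-a|$ with $a \in L$ have no minimum. The closed discs with center $\alpha(a)$ and radius $|x-a|$ are nested, so they have a common point $y \in \Omega$. Then $|y - \alpha(a)| = |x-a|$ for all $a$, so $x \mapsto y$ is isometric. We conclude by Zorn's lemma. The last assertion holds because a spherically complete field has no proper immediate extension.
\end{proof}

Consequently, for small $L \subseteq \Omega$, every small extension of $L$ embeds in $\Omega$ over $L$, every embedding $L \to \Omega$ extends to an automorphism, and $G_L/I_L = \Aut(\wt{\Omega}/\wt{L})$.

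\begin{lemma}\label{lem.move}
Let $L_0 \subseteq \Omega$ be small, complete and algebraically closed. Let $E, L \subseteq \Omega$ be small extensions of $L_0$, and let $\tau \in G_{L_0}$. Then there is a $G_{L_0}$-conjugate $L_1$ of $L$ such that $\tau|_E$ extends to an element $\tau' \in G_{L_1}$. If $L_0 = C$, we can also arrange the following:
\begin{itemize}
\item[$(a)$] The fields $\wt{E}$ and $\wt{L}_1$ are independent over $k$.
\item[$(b)$] For every valued subfield $E_0 \subseteq E$, the residue field of $E_0 L_1$ is $\wt{E}_0 \wt{L}_1$.
\item[$(c)$] If $\tau \in I_C$, then $\tau' \in I_{L_1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $E' = E \cdot \tau E$. The tensor product norm on $E' \otimes_{L_0} L$ is multiplicative, because $L_0$ is algebraically closed (\cite{Poineau}, \cite[Theorem 9]{BY}). Embed the resulting valued field in $\Omega$ over $E'$, and let $L_1$ be the image of $L$. Tensor product norms are compatible with passage to subspaces. So $\tau \otimes \id$ defines an isometric embedding $E L_1 \to \Omega$, which extends to an automorphism $\tau'$.

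Suppose that $L_0 = C$. Since $C$ is spherically complete with value group $\mathbf{R}_{>0}$, finite-dimensional $C$-subspaces of $E$ have orthonormal bases. The reduction of the normed ring $E_0 \otimes_C L_1$ is therefore $\wt{E}_0 \otimes_k \wt{L}_1$, which proves $(a)$ and $(b)$. If $\tau \in I_C$, then $\tau \otimes \id$ reduces to the identity by $(b)$. We can then take $\beta = \id$ in Lemma \ref{lem.embed}.
\end{proof}

The next two lemmas are where the vanishing of the fibers is used.

\begin{lemma}\label{lem.inv}
For every small $L \subseteq \Omega$, we have $Q(L) = Q(\Omega)^{G_L}$.
\end{lemma}

\begin{proof}
An invariant class $q$ belongs to $Q(E)$ for some small $E \supseteq L$. Suppose that its two pullbacks to $E^{\circ} \otimes_{L^{\circ}} E^{\circ}$ differ. By Lemma \ref{lem.detect}, they differ on a test ring. Since $\sQ$ has vanishing fibers, this test ring is faithfully flat over $V$. We obtain two $L$-embeddings of $E$ in a valued field under which $q$ has different images. The field generated by the two images is small, so it embeds in $\Omega$ over $L$. Both embeddings then extend to elements of $G_L$, contradicting invariance.
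\end{proof}

If $L \subseteq \Omega$ is complete, we write $L^{\circ}\langle z_1, \ldots, z_m \rangle$ for the ring of restricted power series. A class $s$ over this ring has a value $s(a) \in Q(\Omega)$ at each $a \in (\Omega^{\circ})^m$, and $\sigma(s(a)) = s(\sigma a)$ for $\sigma \in G_L$.

\begin{lemma}\label{lem.limit}
Let $L$ be small and complete, let $s \in \sQ(L^{\circ}\langle z_1, \ldots, z_m \rangle)$, and let $a_1, a_2, \ldots \in (\Omega^{\circ})^m$ satisfy $s(a_n) \neq 0$. Fix a nonprincipal ultrafilter $\mathcal{U}$ on the positive integers. Then there is $a \in (\Omega^{\circ})^m$ such that $s(a) \neq 0$ and $|f(a)| = \lim_{\mathcal{U}} |f(a_n)|$ for every polynomial $f$ over $L$.
\end{lemma}

\begin{proof}
The sequence $(a_n)$ gives a map from $L^{\circ}\langle z_1, \ldots, z_m \rangle$ to the ultrapower $W$ of $\Omega^{\circ}$. Since $\sQ$ is finitary, $s$ is nonzero on $W$. Let $t \in V$ be a nonzero nonunit, and put $\frp = \bigcap t^n W$ and $\frakq = \sqrt{tW}$. By (A1), the map
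$$ W \to W_{\frp} \times (W/\frp)_{\frakq} \times W/\frakq$$
is an arc-cover. The outer factors are algebras over $C$ and $k$, so $s$ is nonzero on the middle one. This is the valuation ring of a valued field, with absolute value $\lim_{\mathcal{U}} |\cdot|$. The completion of the subfield generated by $L$ and the coordinates of $(a_n)$ is small. Embedding it in $\Omega$ over $L$ gives the point $a$.
\end{proof}

\subsection{The Smallest Disc of Nonconstancy}\label{sub.disc}

Suppose that $g \in Q(\Omega)$ is nonzero and finite-dimensional, with bound $N$. Let $S \subseteq Q(\Omega)$ be the span of its $G_C$-conjugates.

\begin{notation}
For small algebraically closed $L \subseteq \Omega$, put $S_L = S^{I_L}$. This is a representation of $\Aut(\wt{\Omega}/\wt{L})$, and $\ed(S_L) \leq N$. Indeed, each element is fixed by $G_E$ for some algebraically closed $E \supseteq L$ with $\trdeg(E/L) \leq N$, and $\wt{E}$ is then a field of definition.
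\end{notation}

\begin{lemma}\label{lem.disc}
There is a small algebraically closed $L \subseteq \Omega$ with $\ed(S_L) > 0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.inv}, we must find $L$ such that $S_L \not\subseteq Q(L)$. We proceed in three steps.

{\it Step 1: Reduction to a curve.} The class $g$ is defined over some field $C(x_1, \ldots, x_n)$. Let $i$ be least with $g \in Q(\overline{C(x_1, \ldots, x_i)})$. Since $Q(C) = 0$, we have $i \geq 1$. Let $L_0$ be the completion of $\overline{C(x_1, \ldots, x_{i-1})}$, so that some $\tau \in G_{L_0}$ moves $g$. Apply Lemma \ref{lem.move} to $\tau$, a field over which $g$ is defined, and a spherically complete, algebraically closed extension of $L_0$. We obtain a small, spherically complete, algebraically closed field $L \supseteq L_0$ with $g \notin Q(L)$ and $g \in Q(\overline{L(x_i)})$.

The distance from $x_i$ to $L$ is attained. After an affine change of variable, $L(x_i)$ therefore carries the Gauss norm. The class $g$ is defined over a finite extension of $L(x_i)$. Choose an element $y$ of this extension which lifts a separating transcendence basis of its residue field over $\wt{L}$, and let $E$ be the completion of the extension. The Grauert-Remmert stability theorem (\cite[5.3.2, Theorem 1]{BGR}) says that finite extensions of the completed Gauss field $\widehat{L(y)}$ have no defect. Hence $E^{\circ}$ is finite \'{e}tale over $\widehat{L(y)}{}^{\circ}$.

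{\it Step 2: Reduction to a disc.} If $I_L$ fixes $g$, we are done. Otherwise, choose $\sigma \in I_L$ with $\sigma g \neq g$, and put $c = \sigma y - y$, so that $|c| < 1$. Let $L' \subseteq \Omega$ be a small, complete, algebraically closed field containing $E$ and $c$. By Hensel's lemma, there is a unique $L^{\circ}$-algebra map
$$\theta: E^{\circ} \to L'^{\circ}\langle z \rangle, \qquad \theta(y) = y + cz,$$
which is congruent to the inclusion modulo $c$. Its specializations at $0$ and $1$ are the inclusion and $\sigma|_{E^{\circ}}$, respectively. Put $f = \theta(g)$. Then $f(0) \neq f(1)$. Every value $f(a)$ belongs to $S$, since each specialization of $\theta$ defines an embedding $E \to \Omega$.

{\it Step 3: Shrinking the disc.} Set
$$ \rho = \inf \{ |a-b| : a, b \in \Omega^{\circ}, \ f(a) \neq f(b) \}.$$
Applying Lemma \ref{lem.limit} to $f(z_1) - f(z_2)$, we see that the infimum is attained at some pair $(a,b)$. In particular, $\rho > 0$. Enlarge $L'$ to contain $a$ and $b$, and replace $f(z)$ by $f(a + (b-a)z)$. We still have $f(0) \neq f(1)$, and now $f(u)$ depends only on the residue class of $u$. Consequently $f(u) \in S_{L'}$ for all $u \in \Omega^{\circ}$.

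Choose $u$ whose residue is transcendental over $\wt{L}'$. We claim that $f(u) \notin Q(L')$, which will finish the proof. Suppose that $f(u) = e \in Q(L')$. Choose $v \in \{0,1\}$ with $f(v) \neq e$, and choose $c_n \in C$ with $|c_n| < 1$ and $|c_n| \to 1$. Then $f(v + c_n u) = f(v) \neq e$. Applying Lemma \ref{lem.limit} to $f - e$, we obtain a point $u'$ which induces the Gauss norm on $L'[z]$ and satisfies $f(u') \neq e$. But $u'$ is conjugate to $u$ under $G_{L'}$, so $f(u') = e$. This is a contradiction.
\end{proof}

\subsection{Descent to the Base Field}\label{sub.descent}

\begin{lemma}\label{lem.descend}
The representation $S_C$ is nonzero.
\end{lemma}

\begin{proof}
Choose a small algebraically closed field $L$ for which $\ed(S_L)$ is as large as possible. By Lemma \ref{lem.disc}, there are $r \in S_L$ and $\sigma \in G_L$ such that $u = \sigma r - r$ is nonzero. We show that every $\tau \in I_C$ fixes $u$.

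Let $E \supseteq L$ be a small algebraically closed field with $r, \sigma r \in Q(E)$. Apply Lemma \ref{lem.move} with $L_0 = C$. We obtain a $G_C$-conjugate $L_1$ of $L$ such that $\tau$ agrees on $E$ with an element of $I_{L_1}$. It therefore suffices to show that $u \in S_{L_1}$.

Put $L' = \overline{L L_1}$. By parts $(a)$ and $(b)$ of Lemma \ref{lem.move}, the fields $\wt{E}$ and $\wt{L}'$ are independent over $\wt{L}$. The least fields of definition of $r$ and $\sigma r$ in $S_L$ lie in $\wt{E}$. By (I2), there is $\sigma' \in \Aut(\wt{\Omega}/\wt{L}')$ with $\sigma' r = \sigma r$. Now $r \in S_{L'}$ and $S_{L_1} \subseteq S_{L'}$, and our choice of $L$ gives
$$ \ed(S_{L'}) \leq \ed(S_L) = \ed(S_{L_1}).$$
Lemma \ref{lem.component} shows that $u = \sigma' r - r$ belongs to $S_{L_1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.rankone}]
Suppose that $\sQ$ has a nonzero finite-dimensional class. By Lemma \ref{lem.detect}, it has one over a test ring. This test ring is faithfully flat over $V$, because $\sQ$ has vanishing fibers. Enlarging it, we obtain a nonzero finite-dimensional class $g \in Q(\Omega)$, with $\Omega$ as in Notation \ref{not.omega}.

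The representation $S_C$ is nonzero by Lemma \ref{lem.descend} and satisfies $\ed(S_C) < \infty$. Its invariants lie in $Q(C) = 0$. Proposition \ref{prop.additive} gives a nonzero equivariant additive map $\psi: \wt{\Omega} \to S_C$. Let $x \in \Omega^{\circ}$ have residue $\wt{x}$ transcendental over $k$. Then $\phi = \psi(\wt{x})$ is nonzero and fixed by $G_{C(x)}$. By Lemma \ref{lem.inv}, it belongs to $Q(C(x)) = \sQ(V(x))$. Equivariance and additivity of $\psi$ give $\phi(x+y) = \phi(x) + \phi(y)$. Lemma \ref{lem.generic} now contradicts $\Hom(\Ga, \sQ) = 0$.
\end{proof}

\section{The Riemann-Hilbert Correspondence}\label{sec.proof}
\setcounter{theorem}{0}

We now combine the preceding results. In \S \ref{sub.recognition}, we prove Theorem \ref{thm.recognition}, which implies that every constructible arc-sheaf has the form $\Sol(M)$. In \S \ref{sub.compact}, we show that such an $M$ is compact. Theorem \ref{thm.main} and its corollaries follow in \S \ref{sub.main}.

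\subsection{Proof of the Recognition Theorem}\label{sub.recognition}

\begin{proof}[Proof of Theorem \ref{thm.recognition}]
Let $\sG \in \Arc^+(R)$ have locally finite-dimensional cohomology. By Proposition \ref{prop.valuative} and Lemma \ref{lem.lfd}, we may assume that $R = V$ is a test ring. We treat fields first, and rings of rank one second. In the second case, Proposition \ref{prop.fibers} and the first case show that $\sC = \Err(\sG)$ has vanishing fibers.

By Lemma \ref{lem.solsheaf}, $\sC$ belongs to $\Arc^+(V)$, and we have $\RHom(\Ga, \sC) = 0$. The map from the constant functor $\F_p$ to the fiber of the Artin-Schreier map $\Ga \to \Ga$ is a quasi-isomorphism locally for the \'{e}tale topology. Since $\sC$ is a bounded below \'{e}tale sheaf, it follows that $\sC(V) = \RHom(\F_p, \sC) = 0$.

Suppose that $\sC \neq 0$, and let $\sQ = H^c \sC$ be its lowest nonzero cohomology functor. This is an abelian sheaf with $\sQ(V) = 0$, and $\Hom(\Ga, \sQ) = 0$ by Remark \ref{rem.tower}. By Proposition \ref{prop.field} or \ref{prop.rankone}, it has no nonzero finite-dimensional class. Consider the exact sequence
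$$ H^c \sG \to \sQ \to H^{c+1} \Sol(\RH(\sG)).$$
The first map vanishes on aic valuation rings, since its image consists of finite-dimensional classes. On these rings, $\sQ$ therefore agrees with its image under the second map. That image is locally finite-dimensional by Lemma \ref{lem.lfd}. So $\sQ$ vanishes on all aic valuation rings, contradicting Lemma \ref{lem.detect}.
\end{proof}

Together with Lemma \ref{lem.solsheaf} and Remark \ref{rem.tower}, this gives:

\begin{corollary}
If $R$ has finite weak global dimension, then $\Sol$ is an equivalence from $D^+(\Mod_R^{\perf})$ to the full subcategory of $\Arc^+(R)$ consisting of objects with locally finite-dimensional cohomology.
\end{corollary}

\subsection{Compactness}\label{sub.compact}

\begin{proposition}\label{prop.compact}
Let $M \in D(\Lambda)$. If $\Sol(M)$ is constructible, then $M$ is compact.
\end{proposition}

\begin{lemma}\label{lem.pseudo}
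If $M$ is bounded above and $\Sol(M)$ commutes with products, then $M$ is represented by a bounded above complex of finitely generated free $\Lambda$-modules.
\end{lemma}

\begin{proof}
The right module $\Lambda$ is a direct summand of $P_1$ (Remark \ref{rem.free}). So $(\prod_I \Lambda) \otimes^L_{\Lambda} M \to \prod_I M$ is invertible for every set $I$. Let $H$ be the top cohomology of $M$. Taking $I = H$ and lifting the tautological element of $\prod_H H$, we see that $H$ is finitely generated. Choose a map from a shifted finite free module to $M$ which is surjective onto $H$. Its cofiber satisfies the same hypotheses, and we continue inductively.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.compact}]
By Remark \ref{rem.free}, $M$ is bounded. Represent it by a complex $Y_{\ast}$ as in Lemma \ref{lem.pseudo}, with $Y_n$ in degree $-n$. By Lemma \ref{lem.universal}, we can choose $n$ such that $B \otimes_{\Lambda} Y_{\ast}$ is exact in degrees $< -n$ for every perfect $R$-algebra $B$. The same then holds for $Y_{\ast}$, so it is enough to show that $Z = \coker(Y_{n+1} \to Y_n)$ is compact.

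The functor $B \mapsto \ker(B \otimes_{\Lambda} Y_{n+1} \to B \otimes_{\Lambda} Y_n)$ is corepresented by a finitely presented algebra. Exactness in degree $-n-1$ for all $B$ says precisely that its universal element is a boundary. This condition involves finitely many elements of $R$. We can therefore descend $Y_{n+2} \to Y_{n+1} \to Y_n$, together with this exactness property, to the perfection $R_0$ of a finitely generated subring. Put $\Lambda_0 = R_0[F^{\pm 1}]$, and let $Z_0$ be the resulting cokernel. Taking $B = R_0[x]^{\pf}$ shows that the descended sequence is itself exact. Hence $\Tor_1^{\Lambda_0}(B, Z_0) = 0$ for every perfect $R_0$-algebra $B$.

We claim that all higher Tor groups vanish as well. Write $B = P/I$, where $P$ is a perfected polynomial algebra over $R_0$. By Remark \ref{rem.free}, $P$ has projective dimension $\leq 1$ over $\Lambda_0$. So for $i \geq 1$, the group $\Tor_{i+1}^{\Lambda_0}(B, Z_0)$ injects into $\Tor_i^{\Lambda_0}(I, Z_0)$. Since $I$ is a direct summand of the perfect algebra $R_0 \oplus I$, the claim follows by induction on $i$.

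Thus $\Sol(Z_0)[1]$ is the functor $B \mapsto B \otimes_{\Lambda_0} Z_0$, which commutes with products because $Z_0$ is finitely presented. By Lemma \ref{lem.pseudo}, $Z_0$ has a resolution by finite free modules. The ring $\Lambda_0$ has finite global dimension (\cite[Remark 3.4.4]{BL}, based on \cite{BS}), so $Z_0$ is compact. Finally, the claim for $B = R[x]^{\pf}$ shows that $Z = \Lambda \otimes^L_{\Lambda_0} Z_0$. Hence $Z$ is compact.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sub.main}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The functor $\Sol$ is fully faithful (Proposition \ref{prop.ff}) and carries compact objects to constructible arc-sheaves. Conversely, a constructible arc-sheaf belongs to $\Arc^+(R)$ and has locally finite-dimensional cohomology (Lemmas \ref{lem.universal} and \ref{lem.lfd}). It has the form $\Sol(M)$ by Theorem \ref{thm.recognition}, and $M$ is compact by Proposition \ref{prop.compact}. The statement about the entire derived category follows, because $\Sol$ preserves colimits and every object of $D(\Lambda)$ is a filtered colimit of compact objects.
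\end{proof}

Using Remark \ref{rem.free}, we obtain a statement about abelian categories which, unlike Theorem \ref{thm.BL}, places no condition on the module:

\begin{corollary}\label{cor.abelian}
The category $\Mod_R^{\perf}$ is equivalent to the category of filtered colimits $\sG$ of constructible arc-sheaves for which the cofiber of $\sG(R) \to \sG(R[x])$ is concentrated in degree $1$.
\end{corollary}

\begin{corollary}\label{cor.duality}
Let $\mathbf{1}$ denote the functor $B \mapsto R\Gamma_{\et}(\Spec(B), \F_p)$. The formula $(\mathbb{D}\sG)(B) = \RHom(\sG|_B, \mathbf{1}|_B)$ defines an anti-equivalence from the $\infty$-category of constructible arc-sheaves to itself.
\end{corollary}

\begin{proof}
Write $\sG = \Sol(M)$ with $M$ compact. We have $\mathbf{1} = \Sol(R)$, so Proposition \ref{prop.ff} over $B$ gives $(\mathbb{D}\sG)(B) = \RHom_{\Lambda}(M, B)$. Let $M^{\vee} = \RHom_{\Lambda}(M, \Lambda)$, made into a left module by the anti-involution of $\Lambda$ which fixes $R$ and inverts $F$. Then $\mathbb{D}\sG = \Sol(M^{\vee})[1]$, and $M \mapsto M^{\vee}$ is an anti-equivalence on compact objects.
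\end{proof}

\section{The $p^n$-Torsion Case}\label{sec.witt}
\setcounter{theorem}{0}

The definition of a constructible arc-sheaf makes sense for functors with values in $D^b(\Z)$, and Lemma \ref{lem.universal} holds with the same proof. Let $\Witt$ denote the functor of Witt vectors, and set $\Lambda_{\Witt} = \Witt(R)[F^{\pm 1}]$.

\begin{theorem}\label{thm.witt}
The construction $M \mapsto (\Witt \otimes^L_{\Lambda_{\Witt}} M)[-1]$ is an equivalence from the $\infty$-category of compact objects $M \in D(\Lambda_{\Witt})$ with $M[1/p] = 0$ to the $\infty$-category of $D^b(\Z)$-valued constructible arc-sheaves $\sG$ with $\sG[1/p] = 0$.
\end{theorem}

\begin{proof}
A compact object $M$ with $M[1/p] = 0$ is killed by some $p^n$, so it is a retract of the cofiber $M/p^n$. These objects therefore form the thick subcategory generated by $\Lambda = \Lambda_{\Witt}/p$, which is carried to $\Ga[-1]$.

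For full faithfulness, we regard all functors as defined on finitely presented algebras. It is enough to show that
$$ \RHom_{\Lambda_{\Witt}}(M, \Lambda) \to \RHom_{\Z}(\Witt \otimes^L_{\Lambda_{\Witt}} M, \Ga)$$
is invertible for $M = \Lambda$, and this follows from the case $M = \Lambda_{\Witt}$. There the target is $\RHom_{\F_p}(\Witt/p, \Ga) = \RHom_{\F_p}(\Ga, \Ga)$, so Proposition \ref{prop.ff} applies.

Now let $\sG$ be constructible with $\sG[1/p] = 0$. By Lemma \ref{lem.universal}, it has finitely many nonzero cohomology functors, each killed by a power of $p$. Hence $\sG$ is killed by some $p^n$, and belongs to the thick subcategory generated by $\sG \otimes^L_{\Z} \F_p$. This is an $\F_p$-linear constructible arc-sheaf. By Theorem \ref{thm.main}, it belongs to the thick subcategory generated by $\Ga$.
\end{proof}

\end{document}
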